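# Algebraic closures without ultrafilters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Steinitz's theorem says that every field has an algebraic closure, unique up to isomorphism. It follows from the Boolean prime ideal theorem, and the converse has been a long-standing question. We show that Steinitz's theorem does not even imply that a nonprincipal ultrafilter exists. Our model also satisfies dependent choice, Marshall Hall's marriage theorem, the invariance of dimension, and the Hahn–Banach theorem. We also show that existence of algebraic closures does not imply uniqueness, and we identify the choice principle equivalent to Steinitz's theorem. No large cardinals are used.

## 1. Introduction

An algebraic closure of a field $K$ comes with an embedding of $K$, and isomorphisms of algebraic closures must respect these embeddings. *Steinitz's theorem* is the statement that every field has an algebraic closure and that any two are isomorphic. We write BPI for the Boolean prime ideal theorem (equivalently, the ultrafilter lemma) and DC for dependent choice.

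### Previous results

Neither existence nor uniqueness of algebraic closures is provable in ZF (Läuchli [15], Pincus [16], Hodges [9]). Both follow from BPI (Banaschewski [2]). Whether existence, uniqueness, or their conjunction implies BPI has remained open; see [10, 19]. BPI also implies Marshall Hall's marriage theorem [7] and the invariance of dimension (Halpern [8]). I know of no earlier proof that either of these is strictly weaker than BPI.

The closest separation results are the following.

- Blass [3] constructed a model in which every ultrafilter is principal. Pincus and Solovay [17] obtained this together with DC and the Hahn–Banach theorem.
- Larson and Zapletal [14] and Zapletal [20] separated algebraic from non-algebraic consequences of choice for structures on Polish spaces. For example, relative to an inaccessible cardinal, a transcendence basis for $\mathbb R$ does not give a nonprincipal ultrafilter on $\omega$. These results do not cover statements about all fields.
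- Kátay, Tóth and Vidnyánszky [13] separated BPI from compactness for every finite constraint template with a cyclic polymorphism. Their construction rests on a family of finite cycles with no choice function. Steinitz's theorem excludes such families (Section 2).

### New results

**Theorem A.** *If ZF is consistent, then so is ZF + DC + "every ultrafilter on every set is principal", together with all of the following.*

1. *Steinitz's theorem.*
2. *Hall's theorem: an indexed family of finite sets, any $k$ of which have at least $k$ elements in their union, has an injective choice function. Consequently, any two bases of a vector space have the same cardinality, and so do any two transcendence bases of a field extension.*
3. *The Hahn–Banach theorem.*
4. *Every set injects into $\lambda\times2^\omega$ for some ordinal $\lambda$. In particular, every set can be linearly ordered.*

**Theorem B.** *If ZF is consistent, then so is ZF + DC + "every field has an algebraic closure" + "some field has two non-isomorphic algebraic closures" + "some family of pairs has no choice function".*

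A *heap* is a torsor under a group, regarded as an algebraic structure; the definition is in Section 2.

**Theorem C.** *In ZF, Steinitz's theorem is equivalent to the following principle.*

> **(TC)** *Every inverse system of finite heaps over a directed set has nonempty limit.*

Thus neither implication in
$$\text{BPI}\ \Longrightarrow\ \text{Steinitz's theorem}\ \Longrightarrow\ \text{every field has an algebraic closure}$$
reverses, even over ZF + DC.

### Method

Our models are intersections of decreasing sequences $M_0\supseteq M_1\supseteq\cdots$ of models of ZFC, as in [14, Chapter 4] and [18]. Zapletal [21] recently obtained BPI in such a model by solving a problem in each $M_n$ and taking the limit of the solutions along an ultrafilter. We follow that plan, but replace the ultrafilter by a *heap limit*, an operation that takes limits of sequences in finite heaps.

The extensions of a partial heap limit form a profinite heap, so a heap limit can be built by iterated Haar-random forcing. An ultrafilter would also take limits in the circle. Using the Peter–Weyl theorem, we show that the iteration cannot supply such limits in the intersection model.

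## 2. Steinitz's theorem and finite heaps

This section is in ZF. The Galois theory of finite extensions needs no choice.

A *heap* is a nonempty set with a ternary operation $[a,b,c]$ that is isomorphic to a group with the operation $ab^{-1}c$. Homomorphisms are maps preserving this operation. We use these elementary facts.

- Finite products of heaps are heaps. A nonempty subset closed under the operation is a heap; in a group, these *subheaps* are the cosets of subgroups.
- A simply transitive group action makes a set a heap, by $[gb,b,c]=gc$.
- The isomorphisms between two isomorphic structures form a heap under $\varphi\psi^{-1}\chi$.
- The *translations* $c\mapsto[a,b,c]$ of a heap $H$ form a group $\Gamma(H)$ acting simply transitively on $H$. A homomorphism $p:H\to H'$ induces a unique homomorphism $p_*:\Gamma(H)\to\Gamma(H')$ with $p(gc)=p_*(g)p(c)$.

An element of an inverse limit is called a *thread*.

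**Lemma 2.1.** *Assume TC. For any set of inverse systems of finite heaps, some function selects a thread from each. Every family of nonempty finite sets has a choice function.*

*Proof.* Let the systems be $(H^s_i)_{i\in I_s}$ for $s\in S$. The finite partial functions $u$ with $u(s)\in I_s$ are directed by enlarging the domain and increasing the values. Apply TC to the heaps $\prod_{s\in\operatorname{dom}u}H^s_{u(s)}$. For the second assertion, associate with a finite set $X$ the one-term system consisting of the heap of bijections $|X|\to X$. ∎

### Proof of Theorem C

**TC implies uniqueness.** Let $\Omega,\Omega'$ be algebraic closures of $K$. For each finite normal subextension $E$ of $\Omega/K$, the $K$-embeddings $E\to\Omega'$ have a common image, so they form a finite heap. Restriction maps are homomorphisms. A thread gives a $K$-embedding $\Omega\to\Omega'$, which is necessarily onto.

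**TC implies existence.** We describe two algebraic extensions of an arbitrary field $F$. For monic irreducible $f\in F[X]$, put $E_f=F[X]/(f)$.

*(a) An extension into which every finite abelian Galois extension embeds.* Consider finite sets $s$ of polynomials $f$ for which $E_f/F$ is abelian Galois, and put $R_s=\bigotimes_{f\in s}E_f$. The maximal ideals of $R_s$ are the kernels of its $F$-homomorphisms into a splitting field of $\prod_{f\in s}f$. Hence the abelian group $\prod_{f\in s}\operatorname{Gal}(E_f/F)$ acts transitively on them. Its quotient by the common stabilizer acts simply transitively, so the maximal ideals form a finite heap.

Contraction of ideals is equivariant, hence a heap homomorphism. A thread gives a maximal ideal of $\varinjlim R_s$. The quotient field is the required extension.

*(b) An extension into which every finite Galois extension with nonabelian simple group embeds.* Consider triples $(f,\Delta,\alpha)$, where $E_f/F$ is such an extension, $\Delta$ is a group whose underlying set is a natural number, and $\alpha:\Delta\to\operatorname{Gal}(E_f/F)$ is an isomorphism. Call two triples equivalent if they have the same $\Delta$ and there is a $\Delta$-equivariant $F$-isomorphism between their fields.

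This isomorphism is unique, because $\Delta$ has trivial center. Identifying along these isomorphisms gives one field for each equivalence class, without choice. Each isomorphism type of extension corresponds to finitely many classes. Select one of them by Lemma 2.1.

The tensor product over $F$ of all the selected fields is a field. To see this, suppose that $k$ of them are linearly disjoint. The Galois group of their compositum is a product of nonabelian simple groups. Its only normal subgroups with simple quotient are the kernels of the projections. A further selected field therefore does not embed in the compositum, and so meets it in $F$. By induction, any finitely many selected fields are linearly disjoint.

Now start with $K_0=K$ and apply (a) and (b) alternately, obtaining $K_0\to K_1\to\cdots$. This needs no dependent choice. Fix a limit ordinal $\lambda>\omega$ with $K\in V_\lambda$. Each step stays inside $V_\lambda$, and Lemma 2.1 supplies in advance all the selections that could be needed there.

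Let $f$ be a separable polynomial over some $K_n$. Its Galois groups over the $K_m$, for $m\ge n$, decrease and therefore stabilize. If the stable group were nontrivial, it would have a simple quotient. The next step of the corresponding type would then make the group smaller. So $f$ eventually splits, and $\varinjlim K_n$ is separably closed. Its perfect closure is an algebraic closure of $K$. In positive characteristic the perfect closure is the direct limit along Frobenius, which needs no choice.

**Steinitz's theorem implies TC.** Let $(H_i)$ be an inverse system, with maps $p_{ji}:H_j\to H_i$ for $i\le j$. Put $\Gamma_i=\Gamma(H_i)$ and $\pi_{ji}=(p_{ji})_*$. Form the rational function fields
$$E=\mathbb Q(t_{i,h}:h\in H_i),\qquad E'=\mathbb Q(u_{i,g}:g\in\Gamma_i),$$
where $i$ ranges over all indices. For $i\le j$ put
$$P_{ij}=\prod_{g\in\Gamma_j}(X-u_{j,g}-u_{i,\pi_{ji}(g)}),\qquad Q_{ij}=\prod_{h\in H_j}(X-t_{j,h}-t_{i,p_{ji}(h)}).$$
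Let $K\subseteq E'$ be generated by the coefficients of the $P_{ij}$.

For any $k$ and $h\in H_k$, the substitution $u_{i,g}\mapsto t_{i,g\,p_{ki}(h)}$ is an isomorphism between the subfields generated by the variables with $i\le k$. It sends $P_{ij}$ to $Q_{ij}$ whenever $i\le j\le k$. By directedness, there is a unique embedding $\iota:K\to E$ sending every $P_{ij}$ to $Q_{ij}$.

The polynomials $P_{ii}$ and $Q_{ii}$ show that $E'/K$ and $E/\iota(K)$ are algebraic. By Steinitz's theorem, $\iota$ extends to an isomorphism $\varphi$ from an algebraic closure of $E'$ to one of $E$. Since $\varphi(2u_{i,1})$ is a root of $Q_{ii}$, we have $\varphi(u_{i,1})=t_{i,h_i}$ for a unique $h_i\in H_i$. For $i<j$, the element $t_{j,h_j}+t_{i,h_i}$ is a root of $Q_{ij}$. Hence $h_i=p_{ji}(h_j)$, and $(h_i)$ is a thread. ∎

## 3. Tail models

A *measure algebra* is a complete Boolean algebra with a strictly positive, countably additive probability measure $m$. We use the following standard ZFC facts; see [6, Chapters 32 and 55] and [12].

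- **(M1)** Names for complex numbers, up to forced equality, correspond to complex random variables on the algebra.
- **(M2)** Forcing with a measure algebra preserves cardinals. For every $s:\omega\to\mathrm{Ord}$ in the extension, there is a ground-model sequence $S$ of finite sets of ordinals with $s(n)\in S(n)$ for all $n$.
- **(M3)** A two-step iteration $B*\dot C$ of measure algebras is a measure algebra, with measure $\dot c\mapsto\int\dot m(\dot c)\,dm$. The metric completion of the union of a chain of measure algebras is a measure algebra containing each as a complete subalgebra.

For coding purposes, a *real* is a subset of $V_\omega$. Finite tuples of reals are coded by reals in a fixed absolute way. We write $=^*$ for eventual equality of sequences, $[x]$ for the $=^*$-class of $x$, and $\mathbb T$ for the unit circle.

Throughout this section, $W$ is an extension of $L$ by a measure algebra. It contains a function $G:\omega_1\times\omega\to2$ that is generic over $L$ for the product measure algebra. Let $A\in W$ be any set of reals. Define
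$$G_n=G\restriction(\omega_1\times[n,\omega)),\qquad M_n=L[G_n,A],\qquad N=N(G,A)=\bigcap_nM_n.$$
Here $G_n$ and $A$ are used as predicates. Thus $M_n$ is a model of ZFC containing $G_n$ and $A\cap M_n$. Let $<_n$ be its canonical well-order, and let $\rho_n(x)$ be the position of $x$ in $<_n$.

For $n\ge k$, the construction of $(M_n,<_n)$ can be carried out inside $M_k$, uniformly in $n$, from $G_k$ and $A\cap M_k$. So the models decrease, and $N$ is a definable class of each.

Call a sequence $(a_n)$ *adapted* if $(a_n)_{n\ge k}\in M_k$ for every $k$. Two observations will be used repeatedly.

- If a fixed existential statement with parameters in $N$ holds in every $M_n$, its $<_n$-least witnesses form an adapted sequence.
- An adapted sequence of elements of $N$ belongs to $N$.

Lemmas 3.1 and 3.2 are versions of results in [14, 21]. We include their proofs.

**Lemma 3.1.** *$N$ satisfies ZF + DC.*

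*Proof.* The class $N$ is transitive and closed under the Gödel operations. Each $N\cap V_\alpha$ belongs to every $M_k$, hence to $N$. So $N$ satisfies ZF [12, Theorem 13.9].

Let $R\in N$ be a relation on a nonempty set in which every point has a successor. Fix a point $x_0$, and let $x_{n+1}$ be the $<_n$-least $R$-successor of $x_n$. This is an adapted sequence of elements of $N$. ∎

**Lemma 3.2.** *In $N$, every set $X$ is a well-ordered union of countable sets, and injects into $\lambda\times(\omega^\omega/{=^*})$ for some ordinal $\lambda$.*

*Proof.* Choose $\theta$ above all $\rho_n(x)$ for $x\in X$ and $n\in\omega$. In $L$, enumerate the sequences of finite subsets of $\theta$ as $(S_\xi)_{\xi<\lambda}$. Put
$$X_\xi=\{x\in X:\rho_n(x)\in S_\xi(n)\text{ for all but finitely many }n\}.$$
The sequence $(X_\xi)$ can be defined in every $M_k$, so it belongs to $N$. By (M2), its union is $X$.

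For fixed $\xi$, list each finite set $\{x\in X:\rho_n(x)\in S_\xi(n)\}$ in $<_n$-order. These lists form an adapted sequence of elements of $N$, and they cover $X_\xi$. Thus $X_\xi$ is countable in $N$.

Finally, send $x$ to $(\xi,[r])$, where $\xi$ is least with $x\in X_\xi$ and $r(n)=|S_\xi(n)\cap\rho_n(x)|$. This pair determines $\rho_n(x)$ for all large $n$, so the map is injective. It can be defined in every $M_k$. ∎

**Lemma 3.3.** *If $N$ has no nonprincipal ultrafilter on $\omega$, then every ultrafilter in $N$ is principal.*

*Proof.* Work in $N$. A nonprincipal ultrafilter on $X$ can contain no countable set. Its image under $x\mapsto\min\{\xi:x\in X_\xi\}$ is therefore a nonprincipal ultrafilter on an ordinal.

Let $\kappa$ be the least ordinal carrying a nonprincipal ultrafilter $U$. Then $\kappa$ is an uncountable cardinal. Moreover $U$ is $\kappa$-complete, since otherwise it would project to a nonprincipal ultrafilter on a smaller ordinal. So $\kappa$ is measurable in $L[U]$, and $0^\sharp$ exists. This is impossible in a set-generic extension of $L$. ∎

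**Proposition 3.4.** *In $N$, every field has an algebraic closure.*

*Proof.* Let $K\in N$ be a field. Being an algebraic closure of $K$ is absolute between transitive models. Let $\iota_n:K\to\Omega_n$ be the $<_n$-least algebraic closure whose underlying set is an ordinal. Since $M_n$ satisfies ZFC and contains $\Omega_{n+1}$, there is a $<_n$-least isomorphism $\varphi_n:\Omega_n\to\Omega_{n+1}$ over $K$. The sequence $(\Omega_n,\iota_n,\varphi_n)$ is adapted. In particular, the sequence of underlying ordinals is in $N$.

Let $D$ consist of all $s\in\prod_n\Omega_n$ such that $s(n+1)=\varphi_n(s(n))$ for all large $n$. Each such $s$ is determined by finitely many ordinals and any tail of $(\varphi_n)$. So $D$ is the same set whichever $M_k$ computes it.

Give $\Omega=D/{=^*}$ the coordinatewise operations, and embed $K$ by $a\mapsto[(\iota_n(a))_n]$. These definitions depend only on tails, so the field $\Omega$ and the embedding belong to $N$. In $M_0$, the field $\Omega$ is isomorphic over $K$ to $\Omega_0$. By absoluteness it is an algebraic closure of $K$ in $N$. ∎

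For $\beta<\omega_1$, let $[G]_\beta$ be the set of $G':\omega_1\times\omega\to2$ that differ from $G$ in only finitely many places, all in the row $\{\beta\}\times\omega$. For such $G'$ we have $L[G']=L[G]$ and $N(G',A)=N(G,A)$. With $\beta$ understood, put
$$s_{G'}(n)=\sum_{j<n}G'(\beta,j),\qquad d(G')=\sum_j\bigl(G'(\beta,j)-G(\beta,j)\bigr).$$
Every row of $G$ belongs to $N$, so $s_{G'}\in N$. For all large $n$,
$$s_{G'}(n)=s_G(n)+d(G').\tag{1}$$

**Lemma 3.5.** *For every $x\in N$, there are $\beta<\omega_1$ and a formula with parameters in $L$ that defines $x$ in $W$ from $(G',A)$, for every $G'\in[G]_\beta$.*

*Proof.* Apply (M2) to $(\rho_n(x))_n$ to obtain $S\in L$. Put $r(n)=|S(n)\cap\rho_n(x)|$. Then $r\in M_0$.

Choose a limit $\theta>\omega_1$ with $r\in L_\theta[G,A]$. Take a countable elementary submodel $Y$ of this structure, with its two predicates, such that $r\in Y$. Since $\omega_1=\omega_1^L$, the set $\beta=Y\cap\omega_1$ is an ordinal. The transitive collapse fixes the reals in $Y$. By condensation, its image is $L_{\theta'}[G\restriction(\beta\times\omega),A]$ for some $\theta'$. Thus, for some $\gamma$, the real $r$ is the $\gamma$-th element of $L[G\restriction(\beta\times\omega),A]$.

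Given $G'\in[G]_\beta$, we recover $r$ as the $\gamma$-th element of $L[G'\restriction(\beta\times\omega),A]$. From $r$ and $S$ we recover the ordinals $\rho_n(x)$. For all large $n$ we have $G'_n=G_n$. Hence $x$ is the eventual value of the element at position $\rho_n(x)$ in $L[G'_n,A]$. ∎

**Lemma 3.6.** *Let $\beta<\omega_1$ and let $\zeta\in\mathbb T\cap L$ with $\zeta\ne1$. No formula with parameters in $L$ defines in $L[G]$, from each $G'\in[G]_\beta$, a point $w(G')\in\mathbb T$ such that*
$$w(G')=\zeta^{d(G')}w(G).$$

*Proof.* Suppose that some formula does. For any generic $G$, the assertion that it does so is unchanged on replacing $G$ by a member of $[G]_\beta$.

In $L$, let $f$ be the random variable representing $w(\dot G)$ where this assertion holds, and $0$ elsewhere. Then $f\ne0$. Let $\sigma_j$ flip the coordinate $(\beta,j)$. Almost everywhere, $f\circ\sigma_j$ equals $\zeta f$ or $\zeta^{-1}f$. Hence
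$$\|f\circ\sigma_j-f\|_2=|\zeta-1|\,\|f\|_2$$
for every $j$. But the left side tends to $0$, because functions of finitely many coordinates are dense in $L^2$. ∎

### Proof of Theorem B

Take $W=L[G]$ and $A=\emptyset$. Then $N$ satisfies ZF + DC, and every field in $N$ has an algebraic closure.

Suppose that $F\in N$ chooses from every pair $\{[x],[-x]\}$ with $x\in\{1,-1\}^\omega\cap N$. Apply Lemma 3.5 to $F$, obtaining $\beta$. For $G'\in[G]_\beta$, put $w(G')=1$ if $F$ chooses the class of $((-1)^{s_{G'}(n)})_n$, and $w(G')=-1$ otherwise. By (1), this contradicts Lemma 3.6 with $\zeta=-1$.

So choice for pairs fails in $N$. By Lemma 2.1 and Theorem C, Steinitz's theorem fails. Since existence holds, uniqueness fails. ∎

## 4. Phase maps

This section is in ZFC. A *phase map* for a measure algebra $B$ assigns to each nonzero $f\in L^\infty(B)$ a nonempty finite set $\Phi(f)\subseteq\mathbb T$, so that
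$$\Phi(\zeta f)=\zeta\,\Phi(f)\qquad(\zeta\in\mathbb T).$$
Choice always provides phase maps. We need definable ones.

A *profinite heap* is a closed subheap of a product of finite heaps. As a topological heap it is isomorphic to a profinite group. It therefore has a unique Radon probability measure invariant under its translations. We call the resulting measure algebra its *Haar algebra*.

**Lemma 4.1.** *The Haar algebra of a profinite heap $P$ has a phase map $\Phi_P$, uniformly definable from $P$.*

*Proof.* Decompose $L^2(P)$ into isotypic components for the action of the translation group. This orthogonal decomposition depends only on $P$. By the Peter–Weyl theorem, each component consists of functions factoring through a finite quotient. Each of its members thus has a unique continuous representative, and that representative has finite range.

For $f\ne0$, the squared norms of the components of $f$ have a finite positive sum. So the greatest norm is attained, and by only finitely many components $f_1,\dots,f_k$. Put
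$$\Phi_P(f)=\{z/|z|:z\text{ is a nonzero value of some }f_j\}.$$
Multiplying $f$ by $\zeta$ multiplies every component by $\zeta$ and preserves its norm. ∎

A *Haar iteration* is a chain $(B_\alpha)_{\alpha\le\delta}$ of measure algebras, together with $B_\alpha$-names $\dot P_\alpha$ for profinite heaps, such that:

- $B_0$ is trivial;
- $B_{\alpha+1}$ is the iteration of $B_\alpha$ with the Haar algebra of $\dot P_\alpha$;
- at limits, $B_\alpha$ is the metric completion of $\bigcup_{\gamma<\alpha}B_\gamma$.

**Proposition 4.2.** *Every algebra in a Haar iteration has a phase map, uniformly definable from the iteration.*

*Proof.* We define $\Phi_\alpha$ by recursion. For $B_0$, put $\Phi_0(z)=\{z/|z|\}$.

Let $\alpha$ be a limit and $0\ne f\in L^\infty(B_\alpha)$. Since $\bigcup_{\gamma<\alpha}L^2(B_\gamma)$ is dense in $L^2(B_\alpha)$, there is a least $\gamma<\alpha$ with $\mathbb E(f\mid B_\gamma)\ne0$. Put
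$$\Phi_\alpha(f)=\Phi_\gamma\bigl(\mathbb E(f\mid B_\gamma)\bigr).$$
Linearity of conditional expectation gives the required identity.

Now let $0\ne f\in L^\infty(B_{\alpha+1})$. Regard $f$ as a $B_\alpha$-name $\dot f$ for an element of $L^\infty(\dot P_\alpha)$. Let $k\ge1$ be least such that the event
$$\dot f\ne0\quad\text{and}\quad|\Phi_{\dot P_\alpha}(\dot f)|=k$$
has positive measure. Define $g\in L^\infty(B_\alpha)$ to be the product of the elements of $\Phi_{\dot P_\alpha}(\dot f)$ on this event, and $0$ elsewhere. Then $g\ne0$. Put
$$\Phi_{\alpha+1}(f)=\{z\in\mathbb T:z^k\in\Phi_\alpha(g)\}.$$
Replacing $f$ by $\zeta f$ leaves $k$ and the event unchanged, and replaces $g$ by $\zeta^kg$. Hence $\Phi_{\alpha+1}(\zeta f)=\zeta\,\Phi_{\alpha+1}(f)$. ∎

## 5. The main model

### 5.1 Heap limits and means

Let $\mathcal D$ be the set of pairs $(H,x)$, where $H\in V_\omega$ is a finite heap and $x\in H^\omega$. A *heap limit* on $D\subseteq\mathcal D$ is a function $\mu$ on $D$ with $\mu(H,x)\in H$ that satisfies the following whenever the pairs involved are in $D$.

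- **(L1)** If $x=^*y$, then $\mu(H,x)=\mu(H,y)$.
- **(L2)** If $h:H\to H'$ is a homomorphism, then $\mu(H',h\circ x)=h(\mu(H,x))$.

**Lemma 5.1 (ZFC).** *Let $D$ consist of the members of $\mathcal D$ lying in the union of a chain of inner models; the chain may be empty. Let $\mu$ be a heap limit on $D$. Then the set $P(\mu)$ of heap limits on $\mathcal D$ extending $\mu$ is a profinite heap. In particular, it is nonempty.*

*Proof.* Each requirement on an extension defines a clopen subset of $\prod_{(H,x)\in\mathcal D}H$ that is closed under the heap operation. By compactness, it suffices to satisfy the requirements involving finitely many distinct pairs $(H_i,x_i)$, $i<k$. Arrange that those in $D$ are the ones with $i<l$.

Let $C\subseteq\prod_{i<k}H_i$ be the subheap generated by the values that $x=(x_i)_{i<k}$ takes infinitely often. An instance of (L1) or (L2) among our pairs is an equation $a_j=h(a_i)$, with $h$ a homomorphism. It holds at $x(n)$ for all large $n$, so it holds throughout $C$. If $l=0$, any point of $C$ will do.

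Otherwise, let $C'$ be the projection of $C$ to the first $l$ coordinates. Some finite modification $y$ of $(x_i)_{i<l}$ takes all its values in $C'$, and $(C',y)\in D$. Applying (L2) to the coordinate projections, and then (L1), gives
$$(\mu(H_i,x_i))_{i<l}=\mu(C',y)\in C'.$$
Any lift of this tuple to $C$ satisfies all the requirements. ∎

A *mean* is a finitely additive probability measure on all subsets of $\omega$ that vanishes on finite sets. We recall Solovay's construction of means in random extensions [17].

Let $\nu$ be a mean and $(B,m)$ a measure algebra. For a name $\dot x$ for a subset of $\omega$, the function
$$b\longmapsto\int m\bigl(b\wedge[\![n\in\dot x]\!]\bigr)\,d\nu(n)$$
is finitely additive and bounded by $m$. It is therefore countably additive, and has a Radon–Nikodym derivative $f_{\dot x}$ with values in $[0,1]$.

If $b$ forces $\dot x=\dot y$, then $f_{\dot x}=f_{\dot y}$ on $b$. Likewise, a forced disjoint union gives a sum, $\omega$ gives $1$, and a fixed finite set gives $0$. Evaluating these random variables at the generic filter therefore defines a mean in the extension. We call it the *canonical extension* of $\nu$. The construction commutes with measure-preserving automorphisms of $B$.

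### 5.2 The construction

Let $G:\omega_1\times\omega\to2$ be generic over $L$ for the product measure algebra. Let $\nu_G\in L[G]$ be the canonical extension of the $<_L$-least mean of $L$. Flipping finitely many coordinates preserves measure, so
$$\nu_{G'}=\nu_G\qquad(\beta<\omega_1,\ G'\in[G]_\beta).\tag{2}$$

In $L[G]$, define a Haar iteration $(B_\alpha)_{\alpha\le\omega_1}$ as follows. Write $W_\alpha$ for the extension of $L[G]$ by $B_\alpha$. The stages before $\alpha$ have produced a heap limit $\mu_{<\alpha}$ on $\bigcup_{\gamma<\alpha}\mathcal D^{W_\gamma}$. In $W_\alpha$, let $J_\alpha$ be the set of $=^*$-classes in $\omega^\omega$ that meet no $W_\gamma$ with $\gamma<\alpha$. Use the profinite heap
$$P_\alpha=P(\mu_{<\alpha})\times(\mathbb Z/2)^{J_\alpha\times\omega}.$$

The generic filter for its Haar algebra assigns a value to every coordinate, and every finite part of this assignment extends to a point of $P_\alpha$. The first factor therefore gives a heap limit on $\mathcal D^{W_\alpha}$ extending $\mu_{<\alpha}$. The second gives a map $c_\alpha:J_\alpha\to2^\omega$. Its values are independent random reals, so they are distinct and lie in $W_{\alpha+1}\setminus W_\alpha$.

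Put $B=B_{\omega_1}$ and $W=W_{\omega_1}$. The union of the $B_\alpha$ for $\alpha<\omega_1$ is already metrically complete. Hence every real of $W$ appears at a countable stage. In $W$ we therefore have:

- a heap limit $\mu$ on all of $\mathcal D$;
- an injection $c=\bigcup_\alpha c_\alpha$ from $\omega^\omega/{=^*}$ into $2^\omega$;
- a mean $\nu$, the canonical extension of $\nu_G$.

Let $A$ consist of the codes of the following tuples:
$$\begin{aligned}
&(0,H,x,a)&&\text{with }\mu(H,x)=a,\\
&(1,x,j)&&\text{with }c([x])(j)=1,\\
&(2,x,q)&&\text{with }q\in\mathbb Q\text{ and }q<\nu(x).
\end{aligned}$$
By (M3), $W$ is an extension of $L$ by a measure algebra, so Section 3 applies. **Our model is $N=N(G,A)$.**

The coding ensures that the restrictions of $\mu$, $c$ and $\nu$ to $M_k$ belong to $M_k$. Consequently their restrictions to $N$ belong to $N$.

The construction of the iteration makes no choices: two-step iterations are formed from equivalence classes of names of least rank, and completions from classes of Cauchy sequences. It also never refers to $G$. Together with Proposition 4.2 and (2), this gives the following.

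> **(D)** In $L[G]$, the algebra $B$ and a phase map $\Phi$ for $B$ are definable without parameters. A canonical $B$-name $\dot A$ for $A$ is definable from $\nu_G$. Hence one formula defines this same name from every $G'\in[G]_\beta$.

### 5.3 All ultrafilters are principal

By Lemma 3.3, it suffices to consider $\omega$. Suppose that $U$ is a nonprincipal ultrafilter on $\omega$ in $N$. Lemma 3.5 gives $\beta<\omega_1$ and a formula $\chi$, with parameters in $L$, defining $U$ from $(G',A)$ for every $G'\in[G]_\beta$.

Work in $L[G]$. Let $b\in B$ be the Boolean value of the statement:

> $\chi$ defines one and the same set $\dot U$ from $(G',\dot A)$ for all $G'\in[G]_\beta$, and $\dot U$ is a nonprincipal ultrafilter on $\omega$ in $N(G,\dot A)$.

Then $b\ne0$. Replacing $G$ by a member of $[G]_\beta$ changes neither $b$ nor the set $\dot U$ defined on it.

For $G'\in[G]_\beta$, let $f_{G'}\in L^\infty(B)$ be $0$ outside $b$, and on $b$ let it represent
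$$\lim_{n\to\dot U}\exp\bigl(i\,s_{G'}(n)\bigr).$$
The limit exists because the sequence belongs to the tail model and takes values in the circle. By (D), $f_{G'}$ is uniformly definable in $L[G]$ from $G'$ and parameters in $L$. It is nonzero, and by (1),
$$f_{G'}=e^{i\,d(G')}f_G.$$
Thus $\Phi(f_{G'})=e^{i\,d(G')}\Phi(f_G)$. These finite sets have a common size $k\ge1$. Let $w(G')$ be the product of the elements of $\Phi(f_{G'})$. Then
$$w(G')=(e^{ik})^{d(G')}w(G).$$
Since $\pi$ is irrational, $e^{ik}\ne1$. This contradicts Lemma 3.6.

### 5.4 Steinitz's theorem

We verify TC in $N$. First extend $\mu$ to arbitrary finite heaps by transport along an isomorphism with a heap in $V_\omega$. By (L2), the result does not depend on the isomorphism, and (L1) and (L2) continue to hold.

Let $(H_i)_{i\in I}\in N$ be an inverse system of finite heaps. By compactness, each $M_n$ contains a thread. Let $t_n$ be the $<_n$-least one, and put
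$$t(i)=\mu\bigl(H_i,(t_n(i))_n\bigr).$$
By (L2), $t$ is a thread. By (L1), it can be computed in $M_k$ from $(t_n)_{n\ge k}$ and $\mu\restriction M_k$. Hence $t\in N$. Theorem C now gives Steinitz's theorem in $N$.

### 5.5 The Hahn–Banach theorem

In $N$, let $p$ be a sublinear functional on a real vector space $X$, and let $f\le p$ be a linear functional on a subspace.

The usual ZFC proof of the Hahn–Banach theorem applies to real-valued functionals on vector spaces over any subfield of $\mathbb R$. Applying it in each $M_n$ gives an adapted sequence of $\mathbb R^N$-linear maps $f_n:X\to\mathbb R^{M_n}$ that extend $f$ and satisfy $f_n\le p$. Since $-p(-x)\le f_n(x)\le p(x)$, we can define
$$F(x)=\int f_n(x)\,d\nu(n).$$
This is a linear extension of $f$ dominated by $p$. It can be computed in each $M_k$ from a tail of $(f_n)$ and $\nu\restriction M_k$. Thus $F\in N$, and in particular its values lie in $\mathbb R^N$.

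### 5.6 Linear orders

By Lemma 3.2 and the injection $c\restriction N$, every set in $N$ injects into some $\lambda\times2^\omega$. That set is ordered lexicographically.

Together with Lemma 3.1, this proves all of Theorem A except item 2.

## 6. Hall's theorem in the model

The proof uses two ideas familiar from measurable combinatorics: cancelling cycles in a fractional matching (see [5]), and using a finitely additive measure to orient a tree (compare [1]).

Let $(Y_i)_{i\in I}\in N$ be a family of finite sets satisfying Hall's condition. Assume that $I$ is disjoint from $Y=\bigcup_iY_i$. Consider the bipartite graph with edges $(i,y)$ for $y\in Y_i$. A *fractional matching* is a function $w$ from the edges to $[0,1]$ whose sum is $1$ at each $i\in I$ and at most $1$ at each $y\in Y$. Its *support* is the graph of edges of positive weight.

The $\nu$-average of a sequence of fractional matchings is a fractional matching. Indeed, the equations at $I$ involve finite sums, and the inequalities at $Y$ can be checked on finite partial sums.

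Hall's theorem holds in each $M_n$, so there is an adapted sequence of injective choice functions. Averaging their indicator functions gives a fractional matching $w_0\in N$. We now work in $N$, and fix linear orders on the sets from which we make finite choices.

**Step 1: coloring the cycles.** We color the finite cycles in the support of $w_0$ with countably many colors, so that distinct cycles of the same color share no edge.

For a cycle $C$, let $k(C)$ be the least $k$ such that $C$ has length at most $k$ and all its edges have weight at least $1/k$. Call distinct cycles $C,D$ *neighbors* if $k(C)=k(D)$ and they share an edge. A vertex meets at most $k$ edges of weight at least $1/k$. Hence every cycle has finitely many neighbors.

Fix an injection $C\mapsto(\xi_C,r_C)\in\lambda\times2^\omega$. Label $C$ by $(\xi_C,r_C\restriction n)$, where $n$ is least such that this pair differs from $(\xi_D,r_D\restriction n)$ for every neighbor $D$. Neighbors receive different labels.

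Well-order the labels. By recursion on labels, let $j(C)$ be the least natural number not assigned to a neighbor with a smaller label. Then $(k(C),j(C))$ is the required coloring.

**Step 2: removing the cycles.** Enumerate the colors. Obtain $w_{n+1}$ from $w_n$ by treating all cycles of the $n$-th color simultaneously. On such a cycle, take the least edge of minimum weight $t$. Alternately subtract and add $t$ around the cycle, subtracting at that edge.

The cycles treated are even and edge-disjoint, so this preserves nonnegativity and all vertex sums. An edge of weight zero stays at zero, since any cycle through it has $t=0$. Each cycle has an edge of weight zero once its color has been treated. Therefore
$$w=\int w_n\,d\nu(n)$$
is a fractional matching whose support is a forest.

**Step 3: orienting the forest.** For each component $T$ of this forest, define a finitely additive probability measure on its sets of vertices in $N$ by
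$$m_T(Z)=\nu\{n:\text{the }<_n\text{-least vertex of }T\text{ belongs to }Z\}.$$
The assignment $T\mapsto m_T$ can be computed in every $M_k$, so it belongs to $N$.

Removing an edge splits $T$ into two *half-trees*. Any two half-trees are nested, are disjoint, or cover $T$. If both have measure $1/2$, their symmetric difference therefore has measure $0$ or $1$. So the half-trees of measure $1/2$, if there are any, form exactly two classes modulo null sets, and complementation exchanges these classes. Select one of the two classes for each such $T$.

Call a half-tree *large* if its measure exceeds $1/2$ or it belongs to the selected class. Exactly one side of each edge is large, and any two large half-trees of $T$ intersect. Direct each edge toward its large side. Every vertex then has at most one outgoing edge, since two would give disjoint large half-trees.

**Step 4: matching.** If $i\in I$ has degree one in the forest, its edge has weight $1$. The other endpoint then has no further edge in the forest, and we assign it to $i$.

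Otherwise $i$ has degree at least two, so it has an incoming edge. Assign to $i$ the least $y$ with an edge directed from $y$ to $i$. Each $y$ has at most one outgoing edge, so the resulting choice function is injective. This proves Hall's theorem in $N$.

Finally, let $E,E'$ be two bases of a vector space, or two transcendence bases of a field extension. Each $e\in E$ depends on a least finite subset $Y_e\subseteq E'$. The finite exchange lemma shows that $(Y_e)_{e\in E}$ satisfies Hall's condition. So $E$ injects into $E'$. By symmetry and the Cantor–Bernstein theorem, $|E|=|E'|$.

This completes the proof of Theorem A. ∎

**Remark.** The existence of bases for all vector spaces cannot be added to Theorem A, since it implies the axiom of choice [4]. For background on the other principles considered here, see [10, 11].

## References

1. S. Adams, *Trees and amenable equivalence relations*, Ergodic Theory Dynam. Systems 10 (1990), 1–14.
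2. B. Banaschewski, *Algebraic closure without choice*, Z. Math. Logik Grundlag. Math. 38 (1992), 383–385.
3. A. Blass, *A model without ultrafilters*, Bull. Acad. Polon. Sci. 25 (1977), 329–331.
4. A. Blass, *Existence of bases implies the axiom of choice*, Contemp. Math. 31 (1984), 31–33.
5. M. Bowen, G. Kun and M. Sabok, *Perfect matchings in hyperfinite graphings*, preprint, 2021.
6. D. H. Fremlin, *Measure Theory*, volumes 3 and 5, Torres Fremlin.
7. M. Hall, Jr., *Distinct representatives of subsets*, Bull. Amer. Math. Soc. 54 (1948), 922–926.
8. J. D. Halpern, *Bases in vector spaces and the axiom of choice*, Proc. Amer. Math. Soc. 17 (1966), 670–673.
9. W. Hodges, *Läuchli's algebraic closure of Q*, Math. Proc. Cambridge Philos. Soc. 79 (1976), 289–297.
10. P. Howard and J. E. Rubin, *Consequences of the Axiom of Choice*, American Mathematical Society, 1998.
11. T. Jech, *The Axiom of Choice*, North-Holland, 1973.
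12. T. Jech, *Set Theory*, third millennium edition, Springer, 2003.
13. T. Kátay, L. M. Tóth and Z. Vidnyánszky, *The CSP dichotomy, the axiom of choice, and cyclic polymorphisms*, arXiv:2310.00514.
14. P. Larson and J. Zapletal, *Geometric Set Theory*, American Mathematical Society, 2020, and its electronic supplement.
15. H. Läuchli, *Auswahlaxiom in der Algebra*, Comment. Math. Helv. 37 (1962), 1–18.
16. D. Pincus, *Zermelo–Fraenkel consistency results by Fraenkel–Mostowski methods*, J. Symbolic Logic 37 (1972), 721–743.
17. D. Pincus and R. M. Solovay, *Definability of measures and ultrafilters*, J. Symbolic Logic 42 (1977), 179–190.
18. A. Shani, *Classifying invariants for $E_1$: a tail of a generic real*, arXiv:2112.12881.
19. Q. Yuan, *Is the statement that every field has an algebraic closure known to be equivalent to the ultrafilter lemma?*, MathOverflow, 2010.
20. J. Zapletal, *Noetherian spaces in choiceless set theory*, arXiv preprint, 2021.
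21. J. Zapletal, *The Boolean prime ideal theorem and Vitali sets*, arXiv:2609.17087.
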